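# A Kobayashi–Hitchin correspondence for uniformly RC-positive bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic vector bundle on a compact complex manifold admits a uniformly RC-positive Hermitian metric if and only if its minimal slope is positive for some Gauduchon metric. It follows that every rationally connected projective manifold has a uniformly RC-positive tangent bundle, which answers a question of X. Yang. It also follows that uniform weak RC-positivity implies uniform RC-positivity, which answers a question of K.-R. Wu. On projective manifolds we obtain a converse of the Andreotti–Grauert vanishing theorem in top degree, for bundles of any rank. The proof has two stages. The continuity method on Gauduchon manifolds makes the mean curvature positive. A rapidly oscillating correction then moves the mean curvature into a single tangent direction.

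## 0. Introduction

Let $(E,h)$ be a Hermitian holomorphic vector bundle on a compact connected complex manifold $X$ of dimension $n$. Each vector $v\in T_xX$ defines a self-adjoint curvature endomorphism $R_h(v,\bar v)$ of $E_x$. Following Yang [Y3], we call $h$ *uniformly RC-positive* if at every point there is a vector $v$ for which $R_h(v,\bar v)$ is positive definite. We begin with three special cases.

**Line bundles.** Here the condition says that the curvature form has a positive eigenvalue at every point. Such a metric exists if and only if $E^\vee$ is not pseudo-effective, or equivalently if $E$ has positive degree for some Gauduchon metric [La], [Y2]. On a projective manifold it exists if and only if $H^n(X,E^m\otimes A)=0$ for every line bundle $A$ and all large $m$ [Y2]. This is the top degree case of the converse to the Andreotti–Grauert theorem proposed in [DPS].

**Bundles on curves.** For $n=1$ the condition is Griffiths positivity. A metric with this property exists if and only if every non-zero quotient bundle has positive degree [Ha], [Um], [CF].

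**Tangent bundles.** Yau conjectured that a compact Kähler manifold of positive holomorphic sectional curvature is projective and rationally connected, and Yang proved this in [Y1]. In [Y3] he showed that the conclusion holds for every compact Kähler manifold whose tangent bundle carries a uniformly RC-positive Hermitian metric. In the opposite direction he constructed a Finsler metric. He asked whether every rationally connected manifold has a uniformly RC-positive tangent bundle.

**The general problem.** All three cases are instances of the following problem.

*Characterize, in complex geometric terms, the holomorphic vector bundles which admit a uniformly RC-positive Hermitian metric.*

This article has two goals.

I. To solve this problem on arbitrary compact complex manifolds. We write $\mathbb P(V)$ for the bundle of lines in $V$. The other terms are defined in Section 2.

**Theorem 0.1.** *Let $E$ be a holomorphic vector bundle of rank $r$ on a compact connected complex manifold $X$. The following conditions are equivalent.*

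- (a) *$E$ admits a uniformly RC-positive Hermitian metric.*
- (b) *$E$ is uniformly weakly RC-positive.*
- (c) *There are Hermitian metrics $\omega$ on $X$ and $h$ on $E$ with $i\Lambda_\omega F_h>0$.*
- (d) *There is a Gauduchon metric $\omega$ with $\mu_{\min}(E,\omega)>0$.*
- (e) *The line bundle $\mathcal O(1)$ on $\mathbb P(E^{\oplus r})$ is not pseudo-effective.*

*If $X$ is projective, they are also equivalent to each of the following.*

- (f) *For every line bundle $A$, one has $H^n(X,E^{\otimes m}\otimes A)=0$ for all large $m$.*
- (g) *$E$ is ample on the general member of some covering family of curves.*

II. To apply the result to tangent bundles, and in particular to answer Yang's question.

**Theorem 0.2.** *A compact Kähler manifold is projective and rationally connected if and only if its tangent bundle admits a uniformly RC-positive Hermitian metric.*

**Previous results.** The closest earlier work known to us is the following.

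1. Li, Zhang and Zhang [LZZ] proved that (c) and (d) are equivalent and follow from (a); see also [CLZZ, Theorem 1.5]. They deduced that the tangent bundle of a rationally connected manifold satisfies (c). This gives *RC-positivity*: for each $e\neq0$ there is a vector $v$, depending on $e$, with $h(R_h(v,\bar v)e,e)>0$.
2. Wu [W1] asked whether (b) implies (a). He proved that (b) implies (a) for $S^kE\otimes\det E$, and for $S^kE$ with $k$ large. In [W2] he proved that (b) implies (c).
3. For tangent bundles, conditions of type (f) and (g) are known criteria for rational connectedness [CDP], [KMM].

The main new assertion is that (c) implies (a). It is false for a fixed metric (Example 1.1), so the metric has to be changed. The comparison with (e), (f) and (g) is shorter and rests on the duality theorems of [La] and [BDPP].

We pass from slopes to metrics by the Uhlenbeck–Yau continuity method [UY], in the non-Kählerian form developed by Lübke and Teleman [LT1], [LT2]. This form matters even when $X$ is projective, because the Gauduchon metrics which arise below have no reason to be Kähler. The oscillating correction is modelled on Nash's twist [Nas], on convex integration [Gr], and on the correctors of periodic homogenization [BLP].

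Our metrics on $T_X$ are Hermitian. We do not claim that they are Kähler or have positive holomorphic sectional curvature. The non-uniform analogue of Theorem 0.1 is treated only in a special case (Remark 5.4).

**The structure of the article.** Section 1 treats the pointwise problem and contains the algebraic identity behind the correction. Section 2 introduces the complex geometric conditions and proves (e) ⇒ (d). Section 3 contains the simple implications (a) ⇒ (b) ⇒ (d) and (a) ⇒ (e). Section 4 proves the difficult implications (d) ⇒ (c) ⇒ (a). Section 5 deals with projective manifolds and applications. The Appendix collects the analytic tools.

**Notations and conventions.** $T_X$ is the holomorphic tangent bundle. The Chern curvature is $F_h=\sum R_{j\bar k}\,dz_j\wedge d\bar z_k$, and $R_h(u,\bar w)=\sum R_{j\bar k}u_j\bar w_k$. For a Hermitian metric $\omega$ with orthonormal frame $(e_j)$ we put

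$$K_h=i\Lambda_\omega F_h=\sum_jR_h(e_j,\bar e_j),\qquad L=i\Lambda_\omega\partial\bar\partial .$$

If $s$ is $k$-self-adjoint, then $ke^s$ denotes the metric $k(e^s\,\cdot\,,\cdot)$. Its curvature is

$$F_{ke^s}=F_k+\bar\partial(e^{-s}\partial_ke^s).\tag{1}$$

## 1. The pointwise problem

Let $T$ and $V$ be finite dimensional Hermitian vector spaces. A *curvature tensor* is a map $(u,w)\mapsto R(u,\bar w)\in\operatorname{End}V$ on $T\times T$ which is linear in $u$, antilinear in $w$, and satisfies $R(u,\bar w)^*=R(w,\bar u)$. Its mean curvature is $K=\sum R(e_j,\bar e_j)$, where $(e_j)$ is an orthonormal basis of $T$.

**Example 1.1.** Take $T=V=\mathbb C^2$, $0<\delta<1$, and

$$R(v,\bar v)=2vv^*-(1-\delta)|v|^2\,\mathrm{id}.$$

Then $K=2\delta\,\mathrm{id}$ is positive. But for every $v\ne0$ the endomorphism $R(v,\bar v)$ is negative on $v^\perp$.

Thus $K$ need not be a value of $R(v,\bar v)$. We will write it as the average of such values along a loop on which a given linear form is constant.

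**Definition 1.2.** Vectors $u_1,\dots,u_m\in T$ form a *tight frame* if $\sum_a u_a\otimes\bar u_a=\sum_je_j\otimes\bar e_j$.

The vectors of a tight frame have length at most $1$. Their orthogonal projections to a subspace form a tight frame of that subspace.

**Lemma 1.3.** *Let $u_1,\dots,u_m$ be a tight frame and let $0\neq\xi\in T^\vee$. Let $w_0$ be the unit vector orthogonal to $\ker\xi$ with $\xi(w_0)=|\xi|$. For $1\le a\le m$, let $w_a$ be the orthogonal projection of $u_a$ to $\ker\xi$. For $y\in\mathbb R$ put*

$$v(y)=\sum_{a=0}^me^{iay}w_a,\qquad S(y)=\frac1{|\xi|^2}\sum_{a\ne b}\frac{e^{i(a-b)y}}{(a-b)^2}\,R(w_a,\bar w_b).$$

*Then $S(y)$ is self-adjoint, $1\le|v(y)|\le m+1$, and*

$$R\big(v(y),\overline{v(y)}\big)+|\xi(v(y))|^2\,S''(y)=K\qquad\text{for all }y.\tag{2}$$

**Proof:** Taking adjoints interchanges the terms $(a,b)$ and $(b,a)$ of $S$. The bounds on $|v|$ hold because $w_0$ is a unit vector orthogonal to the other $w_a$, which have length at most $1$.

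The vectors $w_0,\dots,w_m$ form a tight frame of $T$, so $\sum_aR(w_a,\bar w_a)=K$. Hence

$$R(v,\bar v)=K+\sum_{a\neq b}e^{i(a-b)y}R(w_a,\bar w_b)=K-|\xi|^2S''.$$

Finally, $\xi(v(y))=|\xi|$ for all $y$. ∎

In Section 4 the term $|\xi(v)|^2S''$ will be realized as the curvature of a small change of metric.

## 2. The complex geometric conditions

### 2.1 The minimal slope

A Hermitian metric $\omega$ is *Gauduchon* if $\partial\bar\partial\omega^{n-1}=0$. Every conformal class contains such a metric [Ga]. For a Gauduchon metric we put $d\mathrm v=\omega^n/\int_X\omega^n$, so that $\int_X Lf\,d\mathrm v=0$ for all functions $f$.

For a torsion-free coherent sheaf $\mathcal Q\ne0$, choose any metric on $\det\mathcal Q$ and set

$$\deg\mathcal Q=\int_XK_{\det\mathcal Q}\,d\mathrm v=\frac{2\pi n}{\int_X\omega^n}\int_Xc_1(\det \mathcal Q)\wedge\omega^{n-1},\qquad\mu(\mathcal Q)=\frac{\deg\mathcal Q}{\operatorname{rk}\mathcal Q}.$$

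Here $c_1$ is the Bott–Chern class. The *minimal slope* $\mu_{\min}(E,\omega)$ is the infimum of $\mu(\mathcal Q)$ over all non-zero torsion-free quotients of $E$, including $E$ itself.

### 2.2 Uniform weak RC-positivity

Let $\pi:\mathbb P(E^\vee)\to X$ be the projection, and let $\Theta$ be a real $(1,1)$-form which is positive on the fibres. Its *horizontal part* at a point $p$ over $x$ is the Hermitian form on $T_xX$ given by

$$c_p(v)=\min\{|\tilde v|^2_\Theta\ :\ \tilde v\in T_p\mathbb P(E^\vee),\ d\pi(\tilde v)=v\}.$$

Here $|\cdot|_\Theta^2$ is the possibly indefinite Hermitian form associated with $\Theta$.

**Definition 2.1** (see [W1]). $E$ is *uniformly weakly RC-positive* if the line bundle $\mathcal O(1)$ on $\mathbb P(E^\vee)$ has a smooth metric whose Chern form $\Theta$ satisfies two conditions:

1. $\Theta$ is positive on the fibres.
2. For every $x\in X$ there is $v\in T_xX$ such that $c_p(v)>0$ for all $p$ over $x$.

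### 2.3 Pseudo-effectivity

A line bundle is *pseudo-effective* if it has a singular metric with positive curvature current. For a vector bundle $V$, the line bundle $\mathcal O(1)$ on $\mathbb P(V)$ is pseudo-effective exactly when $V$ has a *weight*. By a weight we mean a plurisubharmonic function $\psi\not\equiv-\infty$ on the total space of $V$ such that $\psi(\lambda e)=\psi(e)+\log|\lambda|$.

**Lemma 2.2** (Lamari [La, Lemme 3.3]). *A line bundle on a compact connected complex manifold is pseudo-effective if and only if its degree is non-negative for every Gauduchon metric.*

**Proposition 2.3.** *Condition* (e) *implies* (d).

**Proof:** Let $\pi:Y=\mathbb P(E^{\oplus r})\to X$ and $d=\dim Y$. By Lemma 2.2 there is a Gauduchon metric $\eta$ on $Y$ with

$$\int_Yc_1(\mathcal O(1))\wedge\eta^{d-1}=-\delta<0.$$

The fibre integral $\Omega=\pi_*(\eta^{d-1})$ is a smooth, strictly positive, $\partial\bar\partial$-closed $(n-1,n-1)$-form on $X$. If $n\ge2$, then $\Omega=\omega^{n-1}$ for a Hermitian metric $\omega$ [Mi], and $\omega$ is Gauduchon. If $n=1$, then $\Omega$ is a positive constant and we take any $\omega$.

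Let $\mathcal Q$ be a torsion-free quotient of $E$ of rank $q\ge1$. It gives a non-zero morphism $\Lambda^qE\to\det\mathcal Q$. Send $(e_1,\dots,e_r)$ to the image of $e_1\wedge\dots\wedge e_q$. This defines a non-zero section of $\mathcal O(q)\otimes\pi^*\det\mathcal Q$ on $Y$. That line bundle therefore has non-negative $\eta$-degree, which means that

$$\int_Xc_1(\det\mathcal Q)\wedge\Omega\ \ge\ q\delta .$$

Since $\delta$ does not depend on $\mathcal Q$, we get $\mu_{\min}(E,\omega)>0$. ∎

## 3. Uniformly RC-positive bundles have positive minimal slope

The results of this section are essentially known [Y1], [LZZ], [W2]. We include the short proofs.

**Proposition 3.1.** *Condition* (a) *implies* (b)*, and* (b) *implies* (d).

**Proof:** A metric $h$ on $E$ induces a metric on $\mathcal O(1)$ over $\mathbb P(E^\vee)$ whose Chern form is positive on the fibres. At the line spanned by $h(\cdot,e)$, its horizontal part is $h(R_h(v,\bar v)e,e)/(2\pi|e|^2)$. This proves the first implication.

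Assume (b). Given $x$, choose $v$ as in Definition 2.1. The positive definite tensor $G=v\otimes\bar v+\epsilon G_0$, with $G_0$ positive definite and $\epsilon$ small, satisfies $\langle G,c_p\rangle>0$ for all $p$ over $x$. A smooth extension of $G$ has the same property over nearby points.

The inequality is linear in $G$. A partition of unity and a conformal change therefore give a Gauduchon metric $\omega$ and a constant $\delta>0$ with

$$\operatorname{tr}_\omega c_p\ge\delta\qquad\text{for all }p.$$

Let $\mathcal Q$ be a torsion-free quotient of rank $q$, and put $\mathcal F=\mathcal Q^\vee\subset E^\vee$. Choose a modification $\tilde X\to X$ on which $\mathcal F$ generically defines a subbundle $F$ of the pull-back of $E^\vee$. Pull back $\Theta$ and $\omega$ to $\mathbb P(F)$.

The fibre integrals of $\Theta^{q-1}$ and $\Theta^q$ are $1$ and a representative of $-c_1(F)$, respectively. For a metric induced by a Hermitian metric on $F$ this is the formula for the first Segre form. Changing the metric changes these powers by $\partial\bar\partial$-exact forms.

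Exceptional divisors have degree zero against $\omega^{n-1}$. Moreover, where $\mathcal F$ is a subbundle, the horizontal part $c^F$ of $\Theta|_{\mathbb P(F)}$ satisfies $c^F\ge c$, since the minimum is taken over fewer lifts. Hence

$$\int_Xc_1(\det\mathcal Q)\wedge\omega^{n-1}=\int_{\mathbb P(F)}\Theta^q\wedge\omega^{n-1}=\frac qn\int_{\mathbb P(F)}(\operatorname{tr}_\omega c^F)\,\Theta^{q-1}\wedge\omega^n\ \ge\ \frac{q\delta}n\int_X\omega^n .$$

Thus $\mu_{\min}(E,\omega)\ge2\pi\delta$. ∎

**Proposition 3.2.** *Condition* (a) *implies* (e).

**Proof:** The direct sum metric on $V=E^{\oplus r}$ is uniformly RC-positive. Suppose that $V$ has a weight $\psi$. The upper semicontinuous function $\psi(e)-\log|e|$ descends to $\mathbb P(V)$. It attains a finite maximum at some $e_0\in V_x$.

Take a holomorphic disc through $x$ tangent to a vector $v$ with $R_h(v,\bar v)>0$. Along it, choose a holomorphic section $e(t)$ with $e(0)=e_0$ and vanishing covariant derivative at $0$. Then

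$$\partial_t\partial_{\bar t}\log|e(t)|^2\big|_{t=0}=-\frac{\langle R(v,\bar v)e_0,e_0\rangle}{|e_0|^2}<0 .$$

So $\psi(e(t))-\log|e(t)|$ is strictly subharmonic near $0$ and has a finite maximum at $0$. This is impossible. ∎

## 4. Bundles of positive minimal slope admit uniformly RC-positive metrics

The implications (d) ⇒ (c) ⇒ (a) are the content of the next two theorems.

**Theorem 4.1** (Li–Zhang–Zhang [LZZ]). *Let $\omega$ be a Gauduchon metric with $\mu_{\min}(E,\omega)>0$. Then $E$ admits a metric $h$ with $K_h>0$.*

**Theorem 4.2.** *Let $\omega$ be a Hermitian metric on $X$, and let $h$ be a metric on $E$ with $K_h>0$. Then every $\mathcal C^1$-neighbourhood of $h$ contains a smooth uniformly RC-positive metric.*

We prove Theorem 4.1 in Sections 4.1 and 4.2, by adapting the rescaling argument of [LT2, Section 4.4] to the largest eigenvalue. We prove Theorem 4.2 in Sections 4.3 and 4.4.

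### 4.1 The perturbed equation and a priori estimates

Fix a metric $k$ on $E$ with $\operatorname{tr}K_k$ constant; a conformal change achieves this. By Theorem 6.2, for every $\varepsilon\in(0,1]$ there is a metric $h_\varepsilon=ke^{s_\varepsilon}$ with

$$K_{h_\varepsilon}+\varepsilon s_\varepsilon=0 .\tag{3}$$

The constant which appears in Theorem 6.2 has been absorbed by adding a multiple of the identity to $s_\varepsilon$.

Put $\sigma_\varepsilon=\varepsilon s_\varepsilon$. We must show that $\sigma_\varepsilon$ is negative definite for some $\varepsilon$.

We denote the eigenvalues of $\sigma_\varepsilon$ by $\nu_a$ and the largest one by $\nu_{\max}(\sigma_\varepsilon)$. Matrix entries refer to a $k$-orthonormal eigenbasis. We write $g[\cdot,\cdot]$ for the divided difference of a function $g$, and we put

$$\Phi_\varepsilon(x)=\int_0^{1/\varepsilon}e^{-tx}\,dt .$$

As $\varepsilon\downarrow0$, these positive functions increase to $\Phi_0$. Here $\Phi_0(x)=1/x$ for $x>0$ and $\Phi_0(x)=+\infty$ for $x\le0$.

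**Lemma 4.3.** *There is a constant $C$, independent of $\varepsilon$, such that:*

1. *$|\sigma_\varepsilon|\le C$.*
2. *For every smooth function $g:\mathbb R\to\mathbb R$,*
$$\int_X\Big(\operatorname{tr}\big(g(\sigma_\varepsilon)(\sigma_\varepsilon+K_k)\big)+\sum_{a,b}\Phi_\varepsilon(\nu_a-\nu_b)\,g[\nu_a,\nu_b]\,|(\partial_k\sigma_\varepsilon)_{ab}|^2\Big)d\mathrm v=0 .\tag{4}$$
3. *$\sup_X\nu_{\max}(\sigma_\varepsilon)\le\int_X\nu_{\max}(\sigma_\varepsilon)\,d\mathrm v+C\varepsilon$.*

**Proof:** Write $s=s_\varepsilon$.

1. Proposition 6.1 with $g(x)=x$, together with (3), gives $\frac12L|s|^2\ge\varepsilon|s|^2-|K_k||s|$. Evaluate this at a maximum of $|s|$.

2. Apply Proposition 6.1 to the function $x\mapsto g(\varepsilon x)$, use (3), and integrate. The term involving $L$ disappears because $\omega$ is Gauduchon.

3. Put $w=\varepsilon\log\operatorname{tr}e^{s}$. By (8) and the first statement, $Lw\ge-C\varepsilon$. The Green function of $L$ is bounded below, so $\sup w\le\int w\,d\mathrm v+C\varepsilon$. It remains to note that
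$$\nu_{\max}(\sigma_\varepsilon)\le w\le\nu_{\max}(\sigma_\varepsilon)+\varepsilon\log r .\qquad∎$$

### 4.2 The limit and the quotient it defines

Take $g(x)=x$ in (4). Since $\Phi_\varepsilon\ge\Phi_1$, which is bounded below on bounded intervals, the family $\sigma_\varepsilon$ is bounded in $L^2_1$. Along a sequence $\varepsilon\to0$ it therefore converges, weakly in $L^2_1$ and almost everywhere, to a bounded section $\sigma$.

**Proposition 4.4.** *The eigenvalues of $\sigma$ are constant almost everywhere. The largest one, $\nu$, satisfies $\nu\le-\mu_{\min}(E,\omega)$.*

**Proof:** Let $g$ be smooth and non-decreasing, and fix $\varepsilon_0>0$. For $\varepsilon\le\varepsilon_0$, replacing $\Phi_\varepsilon$ by $\Phi_{\varepsilon_0}$ in (4) can only decrease the integral.

Consider the operator which multiplies the $(a,b)$ entry by

$$\big(\Phi_{\varepsilon_0}(\nu_a-\nu_b)\,g[\nu_a,\nu_b]\big)^{1/2}.$$

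It depends continuously on $\sigma_\varepsilon$, so it converges boundedly almost everywhere. Its value on $\partial_k\sigma_\varepsilon$ thus converges weakly in $L^2$. We use the weak lower semicontinuity of the norm and then let $\varepsilon_0\downarrow0$. With the $\nu_a$ now denoting the eigenvalues of $\sigma$, we obtain

$$\int_X\Big(\operatorname{tr}\big(g(\sigma)(\sigma+K_k)\big)+\sum_{a,b}\Phi_0(\nu_a-\nu_b)\,g[\nu_a,\nu_b]\,|(\partial_k\sigma)_{ab}|^2\Big)d\mathrm v\le0 ,\tag{5}$$

with the convention $\infty\cdot0=0$.

For $g(x)=x$, this shows that almost everywhere

$$(\partial_k\sigma)_{ab}=0\quad\text{whenever }\nu_a\le\nu_b .\tag{6}$$

In particular $\partial\operatorname{tr}\sigma^j=0$ for all $j$. So the eigenvalues are constant.

Let $p$ be the orthogonal projection onto the $\nu$-eigenspace. It is a polynomial in $\sigma$, so it belongs to $L^2_1$. By (6), the only possibly non-zero entries of $\partial_kp$ are

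$$(\partial_kp)_{ab}=\frac{(\partial_k\sigma)_{ab}}{\nu-\nu_b}\qquad\text{for }\nu_a=\nu>\nu_b .$$

Hence $(\partial_kp)p=0$. Taking adjoints, the projection $\varpi=\mathrm{id}-p$ satisfies $(\mathrm{id}-\varpi)\bar\partial\varpi=0$. By Theorem 6.3 it defines a saturated subsheaf $\mathcal F\subsetneq E$, possibly zero, and

$$\deg(E/\mathcal F)=\int_X\big(\operatorname{tr}(pK_k)+|\partial_kp|^2\big)d\mathrm v .$$

Now choose $g$ with $g(\nu)=1$ and $g=0$ at the other eigenvalues. Then (5) becomes

$$\nu\operatorname{rk}(E/\mathcal F)+\deg(E/\mathcal F)\le0 .\qquad∎$$

**Proof** (of Theorem 4.1): By dominated convergence, $\int\nu_{\max}(\sigma_\varepsilon)\,d\mathrm v$ tends to $\nu$, which is negative by Proposition 4.4. By Lemma 4.3.3, $\sigma_\varepsilon$ is negative definite on all of $X$ for small $\varepsilon$ in our sequence. Hence $K_{h_\varepsilon}=-\sigma_\varepsilon>0$. ∎

### 4.3 Preparing the metric at finitely many points

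From now on $\omega$ is any Hermitian metric.

**Lemma 4.5.** *Suppose that $K_h>0$, and let $Z\subset X$ be finite. Every $\mathcal C^1$-neighbourhood of $h$ contains a metric $h'$ such that $K_{h'}>0$ on $X$, and $R_{h'}(v,\bar v)>0$ for all $z\in Z$ and all $0\ne v\in T_zX$.*

**Proof:** Choose disjoint coordinate balls centred at the points $z\in Z$, with coordinates $\zeta$. Choose cut-off functions $\theta_z$ supported in these balls and equal to $1$ near the centres. For constants $A\ge1$ and $0<t\le1$, put

$$\varphi=t\sum_{z\in Z}\theta_z\log\big(|\zeta|^2+t/A\big),\qquad h'=he^{-\varphi}.$$

Then $R_{h'}(v,\bar v)=R_h(v,\bar v)+\partial\bar\partial\varphi(v,\bar v)\,\mathrm{id}$.

At a point of $Z$ we have $i\partial\bar\partial\varphi=A\,i\partial\bar\partial|\zeta|^2$. Fix $A$ so large that the required positivity holds on $Z$.

The function $\varphi$ is plurisubharmonic on a fixed neighbourhood of $Z$. Outside this neighbourhood it is $O(t)$ in $\mathcal C^2$. Hence $i\partial\bar\partial\varphi\ge-Ct\,\omega$ on $X$, and $K_{h'}>0$ for small $t$.

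Finally, $|\varphi|=O(t\log(1/t))$ and $|d\varphi|=O(\sqrt t)$ as $t\to0$. ∎

### 4.4 The oscillating correction

**Lemma 4.6.** *Let $f:X\to\mathbb R$ be smooth. Let $\Sigma(x,y)$ be an $h$-self-adjoint endomorphism of $E_x$ which is smooth in $(x,y)\in X\times\mathbb R$ and $2\pi$-periodic in $y$. Put*

$$s_N(x)=N^{-2}\,\Sigma(x,Nf(x)),\qquad h_N=he^{-s_N}.$$

*Then $h_N\to h$ in $\mathcal C^1$ as $N\to\infty$. Moreover, uniformly in $x\in X$ and $v\in T_xX$,*

$$R_{h_N}(v,\bar v)=R_h(v,\bar v)+|\partial f(v)|^2\,\Sigma_{yy}(x,Nf(x))+O\big(|v|^2/N\big).$$

**Proof:** Let $\nabla$ be the Chern connection of $h$. We have $s_N=O(N^{-2})$, $\nabla s_N=O(N^{-1})$ and $\nabla^2s_N=O(1)$. In local coordinates, (1) gives

$$R^{h_N}_{j\bar k}=R^h_{j\bar k}-\nabla_{\bar k}\big(e^{s_N}\nabla_je^{-s_N}\big)=R^h_{j\bar k}+\nabla_{\bar k}\nabla_js_N+O\big(|\nabla s_N|^2+|s_N||\nabla^2s_N|\big).$$

The error term is $O(N^{-2})$. By the chain rule,

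$$\nabla_{\bar k}\nabla_js_N=f_jf_{\bar k}\,\Sigma_{yy}+O(N^{-1}).\qquad∎$$

**Proof** (of Theorem 4.2):

*Step 1. The choices.* Choose a Morse function $f$ on $X$, and let $Z$ be its finite set of critical points. Since $f$ is real, $\partial f$ vanishes only on $Z$.

By Lemma 4.5, we may assume that there are a neighbourhood $U$ of $Z$ and a constant $c>0$ such that

$$K_h\ge c\,\mathrm{id}\ \text{ on }X,\qquad R_h(v,\bar v)\ge c|v|^2\,\mathrm{id}\ \text{ on }U.\tag{7}$$

Let $\chi:X\to[0,1]$ be smooth, equal to $0$ near $Z$ and to $1$ outside $U$.

Choose smooth vector fields $u_1,\dots,u_m$ which form a tight frame at every point. To obtain them, multiply local orthonormal frames by cut-off functions whose squares add up to $1$.

*Step 2. The new metric.* At each $x\in X\setminus Z$, apply Lemma 1.3 to the tensor $R_h$, the frame $(u_a(x))$ and the form $\xi=\partial f(x)$. This gives $v(x,y)$ and $S(x,y)$. They are smooth on $(X\setminus Z)\times\mathbb R$ and $2\pi$-periodic in $y$.

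The product $\Sigma=\chi S$ extends by zero to a smooth family over $X\times \mathbb R$. Let $h_N$ be the associated metric from Lemma 4.6, and put

$$v_N(x)=v(x,Nf(x))\qquad(x\in X\setminus Z).$$

*Step 3. Positivity.* We have $1\le|v_N|\le m+1$. By Lemma 4.6 and identity (2),

$$R_{h_N}(v_N,\bar v_N)=(1-\chi)\,R_h(v_N,\bar v_N)+\chi\,K_h+O(1/N),$$

uniformly on $X\setminus Z$. The function $1-\chi$ vanishes outside $U$. So by (7), the sum of the first two terms on the right is $h$-self-adjoint and at least $c\,\mathrm{id}$.

For large $N$, all eigenvalues of $R_{h_N}(v_N,\bar v_N)$ therefore have real part at least $c/2$. This endomorphism is $h_N$-self-adjoint, so it is positive definite.

Near $Z$ we have $h_N=h$, so at the points of $Z$ every non-zero vector works. Thus $h_N$ is uniformly RC-positive for large $N$, and $h_N\to h$ in $\mathcal C^1$. ∎

We have now proved (a) ⇒ (b) ⇒ (d) ⇒ (c) ⇒ (a) and (a) ⇒ (e) ⇒ (d). This establishes the first part of Theorem 0.1.

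## 5. Examples and applications

### 5.1 Projective manifolds

By a *covering family of curves* we mean an irreducible algebraic family of non-constant morphisms $f_t:C_t\to X$, from smooth connected projective curves, whose images cover a dense subset of $X$. We use three known facts.

- A line bundle on a projective manifold is pseudo-effective if and only if it has non-negative degree on every covering family of curves [BDPP, Theorem 0.2].
- On a projective manifold $Y$ there is an ample line bundle $H$ such that $H^0(Y,M\otimes H)\ne0$ for every pseudo-effective line bundle $M$ [Nak, V.1.4].
- A bundle on a curve is ample if and only if all its non-zero quotient bundles have positive degree [Ha].

By Serre duality, (f) is equivalent to the vanishing of $H^0(X,(E^\vee)^{\otimes m}\otimes A)$ for every line bundle $A$ and all large $m$.

**Proof** (of the second part of Theorem 0.1): Let $V=E^{\oplus r}$ and $\pi:Y=\mathbb P(V)\to X$.

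(e) ⇒ (g). There is a covering family $g_t:C_t\to Y$ on which $\mathcal O(1)$ has negative degree. These curves are not contained in fibres of $\pi$. So the maps $f_t=\pi\circ g_t$ form a covering family of $X$.

The line bundle $M_t=g_t^*\mathcal O(-1)$ has positive degree. Its inclusion in $f_t^*E^{\oplus r}$ defines a morphism

$$M_t^{\oplus r}\longrightarrow f_t^*E .$$

For general $t$, the curve meets the open set of points $[e_1,\dots,e_r]\in Y$ for which $(e_1,\dots,e_r)$ is a basis. The morphism is then generically bijective. Every quotient bundle of $f_t^*E$ of rank $q$ thus has degree at least $q\deg M_t>0$. Hence $f_t^*E$ is ample.

(g) ⇒ (f). For general $t$, every non-zero quotient of $f_t^*E$ has slope at least $1/r$. In characteristic zero, the maximal slope is additive under tensor products. So all subsheaves of $f_t^*((E^\vee)^{\otimes m}\otimes A)$ have slope at most

$$-m/r+\deg f_t^*A .$$

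This bound is independent of $t$ and is negative for large $m$. Any section of $(E^\vee)^{\otimes m}\otimes A$ then vanishes on the general curve of the family, and hence on $X$.

(f) ⇒ (e). Suppose that $\mathcal O(1)$ is pseudo-effective. Write the ample bundle $H$ above as $\mathcal O(l)\otimes\pi^*A$. Then

$$H^0(X,S^{m+l}V^\vee\otimes A)\neq0\qquad\text{for all large }m.$$

But $S^jV^\vee$ is a subbundle of $(V^\vee)^{\otimes j}$, which is a direct sum of copies of $(E^\vee)^{\otimes j}$. This contradicts (f). ∎

### 5.2 Tangent bundles

**Proof** (of Theorem 0.2): A rationally connected projective manifold of positive dimension has a covering family of rational curves on which $T_X$ is ample [KMM]. So $T_X$ satisfies (g), and therefore (a). The converse is Yang's theorem [Y3]. ∎

**Remark 5.1.** In general the single direction cannot be replaced by a plane. On a surface, positivity for all non-zero vectors of a plane is Griffiths positivity. It implies that $T_X$ is ample, which fails already for $\mathbb P^1\times\mathbb P^1$.

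Criterion (e) also gives information without any Kähler hypothesis.

**Corollary 5.2.** *The existence of a uniformly RC-positive metric on the tangent bundle is a bimeromorphic invariant of compact connected complex manifolds.*

**Proof:** It suffices to treat a modification $\beta:X'\to X$ between manifolds. It is an isomorphism over the complement of an analytic subset of codimension at least two.

A weight on $T_X^{\oplus n}$, composed with $(d\beta)^{\oplus n}$, is a weight on $T_{X'}^{\oplus n}$. Conversely, a weight on $T_{X'}^{\oplus n}$ gives a plurisubharmonic function on $T_X^{\oplus n}$ outside an analytic subset of codimension at least two. This function extends plurisubharmonically, and the extension is a weight. Now apply the equivalence of (a) and (e). ∎

### 5.3 The number of copies in condition (e)

**Example 5.3.** One cannot replace $E^{\oplus r}$ by $E$ in (e). Let $X$ be a projective K3 surface. Then $\mathcal O(1)$ on $\mathbb P(T_X)$ is not pseudo-effective [Nak], [BDPP, Section 7]. But $T_X$ has degree zero for every Gauduchon metric, so it violates (d).

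**Remark 5.4.** Yang [Y1] also asked whether a bundle $V$ is RC-positive as soon as $\mathcal O(1)$ on $\mathbb P(V)$ is not pseudo-effective. The proof of Proposition 2.3 applies unchanged to $\mathbb P(E^{\oplus k})$ for any $k\ge\operatorname{rk}E$. So the answer is positive for the bundles $V=E^{\oplus k}$ with $k\ge\operatorname{rk}E$, and the metric can even be taken uniformly RC-positive. We do not settle the question for general $V$.

## 6. Appendix

### 6.1 An identity for Chern connections

For $g(x)=x$, the following identity is the one proved in [LT2, Section 6.4].

**Proposition 6.1.** *Let $h=ke^s$, and let $\lambda_a$ be the eigenvalues of $s$. Let $g$ be a smooth real function with primitive $G$. Then*

$$\operatorname{tr}\big(g(s)(K_h-K_k)\big)=-L\operatorname{tr}G(s)+\sum_{a,b}\Phi_1(\lambda_a-\lambda_b)\,g[\lambda_a,\lambda_b]\,|(\partial_ks)_{ab}|^2 .$$

*Moreover,*

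$$L\log\operatorname{tr}e^s\ \ge\ \frac{\operatorname{tr}\big(e^s(K_k-K_h)\big)}{\operatorname{tr}e^s}.\tag{8}$$

**Proof:** In an orthonormal eigenbasis at a point, the derivative of a function of $s$ is

$$(\nabla g(s))_{ab}=g[\lambda_a,\lambda_b]\,(\nabla s)_{ab}.$$

Put $\alpha=e^{-s}\partial_ke^s$. Then $\alpha_{ab}=\Phi_1(\lambda_a-\lambda_b)(\partial_ks)_{ab}$. Since $\Phi_1(0)=1$, we get $\operatorname{tr}(g(s)\alpha)=\partial\operatorname{tr}G(s)$. By (1) and the Leibniz rule,

$$\operatorname{tr}\big(g(s)(F_h-F_k)\big)=\bar\partial\partial\operatorname{tr}G(s)+\operatorname{tr}\big(\alpha\wedge\bar\partial g(s)\big).$$

Apply $i\Lambda_\omega$ and use $(\bar\partial s)_{ba}=\overline{(\partial_ks)_{ab}}$. This gives the identity.

For (8), take $g=G=\exp$. All terms of the sum are non-negative. By the Cauchy–Schwarz inequality, the diagonal terms satisfy

$$\sum_ae^{\lambda_a}|(\partial_ks)_{aa}|^2\ge\frac{|\partial\operatorname{tr}e^s|^2}{\operatorname{tr}e^s}.$$

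Dividing the identity by $\operatorname{tr}e^s$ gives (8). ∎

### 6.2 Two results from the continuity method

In both statements $(X,\omega)$ is a compact Gauduchon manifold and $(E,k)$ is a Hermitian holomorphic bundle. No stability is assumed.

**Theorem 6.2** ([LY], [LT1, Chapter 3]; see [LNZ, Section 3] for this formulation). *Suppose that $\operatorname{tr}K_k$ is constant. For every $\varepsilon\in(0,1]$ there is a smooth $k$-self-adjoint endomorphism $s$ with*

$$K_{ke^s}-\mu(E)\,\mathrm{id}+\varepsilon s=0 .$$

**Theorem 6.3** ([UY]; see [LT1, Chapter 3]). *Let $\varpi\in L^2_1(\operatorname{End}E)$ satisfy $\varpi^2=\varpi=\varpi^*$ and $(\mathrm{id}-\varpi)\bar\partial\varpi=0$. Then $\varpi$ is almost everywhere the orthogonal projection onto a saturated coherent subsheaf $\mathcal F\subset E$, and*

$$\deg\mathcal F=\int_X\big(\operatorname{tr}(\varpi K_k)-|\bar\partial\varpi|^2\big)d\mathrm v .$$
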